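\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\BA}{{\mathbb A}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Selh}{\mathop{\widehat{\operatorname{Sel}}}}
\newcommand{\Gh}{\widehat{\Gamma}}
\newcommand{\ab}{{\text{\rm f-ab}}}
\newcommand{\diw}{{\text{\rm div}}}
\newcommand{\tors}{{\text{\rm tors}}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Ad}[2]{#1(\BA_{#2})_{\bullet}}

\newenvironment{Proof}{\par\noindent{\sc Proof:}}%
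                      {\hspace*{\fill}\nobreak$\Box$\par\medskip}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Examples}[Theorem]{Examples}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Finiteness of Brauer sets]%
      {Finiteness of the Brauer set\\
       for curves with many maps to an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $E$ be an elliptic curve of rank $r \ge 1$ over a number field~$k$,
  and suppose that $\Sha(k,E)$ has trivial divisible subgroup. We prove
  that the Brauer set of a curve $C/k$ is finite if the Jacobian of~$C$
  has a quotient~$E^n$ with $n \ge c\,r\,(t+1)$. Here $c$ is an absolute
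  constant, and $t$ is the length of the longest tower of non-Galois
  coverings of curves of genus~$\ge 2$ below~$C$. It follows that
  Stoll's conjecture, which says that the Brauer set consists of the
  rational points, holds for all but finitely many curves on $C \times C$.
  Without any hypothesis on~$\Sha$, we prove the finiteness statement
  predicted by the adelic Mordell-Lang conjecture for nondegenerate
  subvarieties of~$E^n$ whose dimension is small compared with~$n/r$.
\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}

This paper is about the size of the set that finite abelian descent
leaves on a curve when no quotient of rank zero is available.

Let $C$ be a smooth projective geometrically connected curve of genus
$g \ge 2$ over a number field~$k$, with Jacobian~$J$. Write $\Ad{C}{k}$
for its set of adelic points, with each archimedean factor replaced by its
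set of connected components, and $\Ad{C}{k}^\ab$ for the subset of points
that lift to some twist of every torsor under a finite abelian group scheme.
Stoll~\cite{Stoll} showed that this subset is the Brauer set, so that
\[ C(k) \subset \Ad{C}{k}^\ab = \Ad{C}{k}^{\Br} \subset \Ad{C}{k} \,, \]
and he conjectured that the first inclusion is always an equality. When
$\Sha(k,J)$ is finite and $C$ is embedded in~$J$, the Brauer set is the
intersection of $\Ad{C}{k}$ with the closure of~$J(k)$,
see~\cite{Scharaschkin}. The conjecture is therefore a special case of the
`adelic Mordell-Lang conjecture' \cite[Question~3.12]{Stoll}, which deals
with the corresponding intersection for a subvariety of an abelian variety.

Stoll proved his conjecture for curves that map nontrivially to an abelian
variety~$A$ with $A(k)$ finite and $\Sha(k,A)_\diw = 0$. Over global
function fields much more is known, see \cite{PoonenVoloch}
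and~\cite{Creutz}. Over number fields, the main general evidence in positive
rank is a heuristic of Poonen~\cite{Poonen}. The closure of the Mordell-Weil
group is then uncountable, and Faltings' theorem does not even show that the
Brauer set is countable. If all finite \'etale coverings are allowed and $k$
has no CM subfield, then Betts and Stix~\cite{BettsStix} prove that the
surviving adelic points have finite image in~$C(k_v)$ for each finite
place~$v$. Their argument depends on non-abelian coverings.

We study the situation in which Dem'janenko~\cite{Demjanenko} and
Manin~\cite{Manin} proved cases of the Mordell conjecture. They showed
that $C(k)$ is finite if $J$ has a quotient~$E^n$, where $E$ is an elliptic
curve of rank $r < n$. Our main result is an analogue for the Brauer set.
Let $t(C)$ be the maximal length of a tower
$C \to C_1 \to \dots \to C_t$ over~$\bar{k}$ in which all curves have genus
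at least~$2$ and no step is Galois. Thus $t(C) \le \log_3(g-1)$, and
$t(C) = 0$ if $C$ covers no other curve of genus at least~$2$.
In Thm.~\ref{Main} we prove:

\smallskip\noindent
{\em There is an absolute constant~$c$ with the following property. Let $E/k$
be an elliptic curve of rank $r \ge 1$ with $\Sha(k,E)_\diw = 0$. If $E^n$ is
a quotient of~$J$ and $n \ge c\,r\,(t(C)+1)$, then $\Ad{C}{k}^{\Br}$ is finite.}
\smallskip

The number field and the rank are arbitrary, $E$ may or may not have complex
multiplication, and nothing is assumed about the other factors of~$J$. There
is a version for varieties of any dimension, in which $\Sha$ plays no role and
only reductions modulo primes are used, see Thm.~\ref{AML}:

\smallskip\noindent
{\em Let $X \subset E^n$ be a subvariety such that $X - X$ has finite
intersection with every algebraic subgroup of dimension at most $c\,r \dim X$.
Then only finitely many points of the adelic closure of~$E(k)^n$ lie on~$X$.}
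\smallskip

These results fall short of Stoll's conjecture: for a given curve we do not
show that the finitely many surviving points are rational. They do, however,
imply the conjecture for many curves. If $C$ is as in the main result, then
the conjecture holds for all but finitely many curves on $C \times C$
(Thm.~\ref{AlmostAll}), and every rational point of~$C$ lifts to an abelian
\'etale covering for which it holds (Thm.~\ref{Neighborhood}).

\medskip

Poonen's heuristic assumes that the orders $\#J(\F_v)$ are often very smooth
and that the conditions at different places are independent. Our proof uses
neither assumption. If the Brauer set is infinite, it contains two points that
are very close. Their difference~$z$ in~$E^n$ is divisible by all integers
below some large~$q$, but not by~$q$. The Chebotarev theorem and the box
principle give an integer~$m$ and at least~$q^{2/3}$ places~$v$ at which $z$
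has nonzero reduction and at which $\#E(\F_v)$ equals $m$ times a product of
distinct primes less than~$q$. Since $n$ is much larger than~$r$, there are
many linear relations with small coefficients that the coordinates of~$z$
satisfy at {\em all} of these places. The arithmetic Nullstellensatz allows
only $O(q^{1/2})$ such places.

Two recent results are essential. The first is the zero-free half-plane for
all Dedekind zeta functions~\cite{Liu}, which extends the work of
OpenAI~\cite{OpenAIQRH} on Dirichlet $L$-functions. The second is the abelian
Zilber-Pink conjecture~\cite{OpenAIZP}. Both are at present preprints.
Several steps also have older models. The box principle applied to cofactors
goes back to Prachar's work on $p-1$ \cite{Prachar}. Small relations modulo an
integer are used by Bartolom\'e, Bilu and Luca~\cite{BBL} for Skolem's
conjecture in rank one. Unlikely intersections are transferred to reductions
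modulo primes in \cite{CKSZ} and~\cite{BCMOS}. The Kummer theory is a
quantitative form of~\cite[\S\,3]{Stoll}.

\medskip

Section~\ref{Prelim} fixes notation and states the results we quote.
In Section~\ref{Ell} we construct places with a common cofactor, and in
Section~\ref{Rel} we bound the number of places at which given linear
relations can be solved. Section~\ref{Iso} plays these two estimates against
each other. We apply the outcome to curves in Section~\ref{Curves} and deduce
cases of Stoll's conjecture in Section~\ref{RatPts}. The limits of the method
are described in Section~\ref{Disc}.


\section{Preliminaries} \label{Prelim}

Throughout, $k$ is a number field with absolute Galois group~$\CG_k$, and
$E$ is an elliptic curve over~$k$. We set $k_N = k(E[N])$. Curves denoted by
$C$, $C'$, etc., are smooth, projective and geometrically connected.
Algebraic subgroups are taken over~$\bar{k}$ and need not be connected.
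For $a \in \Z^n$ and $P = (P_1, \dots, P_n) \in E^n$, we write
$a \cdot P = \sum_i a_i P_i$.

Let $A/k$ be an abelian variety and
$\Selh(k,A) = \varprojlim \Sel^{(N)}(k,A)$. We use the following facts
from~\cite{Stoll}.
\begin{enumerate}\addtolength{\itemsep}{1mm}
  \item[(S1)] $\Selh(k,A)$ embeds into $\Ad{A}{k}$ with image $\Ad{A}{k}^\ab$.
        Its torsion subgroup is $A(k)_\tors$. It contains the profinite
        completion $\widehat{A(k)}$, with equality when $\Sha(k,A)_\diw = 0$
        (\S\,2, Prop.~3.7 and~\S\,6).
  \item[(S2)] One positive integer kills all the groups $H^1(k(A[N])/k, A[N])$
        (Lemma~3.1).
  \item[(S3)] Given finitely many elements of infinite order in $\Selh(k,A)$,
        there are integers~$N$ such that all their images in $\Sel^{(N)}(k,A)$
        have order as large as we like. There is also a finite place at which
        all of them are nonzero (Lemmas 3.4 and~3.5).
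  \item[(S4)] The sets $\Ad{X}{k}^\ab$ are compact and are mapped into each
        other by morphisms and by finite extensions of~$k$ (\S\,5, in
        particular Props.\ 5.9 and~5.16). For a curve,
        $\Ad{C}{k}^\ab = \Ad{C}{k}^{\Br}$ (Cor.~7.3).
  \item[(S5)] Let $C$ have positive genus and let $Z \subset C$ be finite.
        If $P \in \Ad{C}{k}^\ab$ satisfies $P_v \in Z(k_v)$ for all
        finite~$v$, then $P \in Z(k)$ (Thm.~8.2).
\end{enumerate}
For a subgroup $\Gamma \subset E(k)$, we view
$\Gh = \Gamma \otimes \widehat{\Z}$ as a subgroup of $\Selh(k,E)$.

We write $\bar{P}_v$ for the reduction of an adelic point~$P$ at a place~$v$
of good reduction, and $Nv = \#\F_v$. Varieties and morphisms over~$k$ are
tacitly spread out over a ring of $S$-integers, so that expressions like
$\varphi(V(\F_v))$ make sense for all but finitely many~$v$. The choice of
models affects only finitely many places.

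The first of the three further results we need is the quasi-Riemann
hypothesis.

\begin{Theorem}[{\cite[Cor.~19.2]{Liu}}] \label{QRH}
  There is an absolute constant $0 < \delta \le 1/2$ such that no Dedekind
  zeta function has a zero with real part greater than $1 - \delta$.
\end{Theorem}

According to~\cite{FSW}, a preprint contributed by Cureton and Thorner obtains
this with $\delta = 1/6000$. We fix~$\delta$ and set
\begin{equation} \label{Const}
  c_0 = \lceil 414/\delta \rceil \qquad\text{and}\qquad c = 7 c_0 \,.
\end{equation}

Let $W$ be an irreducible subvariety of an abelian variety over~$\bar{\Q}$,
and let $T$ be the smallest torsion coset containing~$W$. A component~$Y$ of
$W \cap H$, where $H \subset T$ is a torsion coset, is {\em atypical} if
$\dim Y > \dim W + \dim H - \dim T$.

\begin{Theorem}[\cite{OpenAIZP}] \label{ZP0}
  $W$ has only finitely many maximal atypical subvarieties.
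\end{Theorem}

\begin{Corollary} \label{ZP}
  If the points of~$W$ that lie in algebraic subgroups of dimension at most~$s$
  are Zariski dense in~$W$, then $W$ lies in an algebraic subgroup of dimension
  at most $s + \dim W$.
\end{Corollary}

\begin{Proof}
  Otherwise $\dim T > s + \dim W$, and each of these points lies on an atypical
  subvariety. Since $W$ itself is not atypical, this contradicts
  Thm.~\ref{ZP0}.
\end{Proof}

Finally, we need the arithmetic Nullstellensatz of D'Andrea, Krick and Sombra,
in a crude form. For a polynomial~$f$ with integer coefficients, let $\|f\|$
be the sum of the absolute values of the coefficients. We call
$\max\{1, \deg f, \log \|f\|\}$ the {\em size} of~$f$.

\begin{Theorem}[{\cite[Thm.~1]{DKS}}] \label{Null}
  Let $V$ be a closed $\Q$-subvariety of an affine space, of pure
  dimension~$e$. Suppose that at most $e+1$ integer polynomials~$f_i$ of size
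  at most~$h$ have no common zero on~$V$. Then there are integer
  polynomials~$g_i$ and an integer $b \neq 0$ such that $b = \sum_i g_i f_i$
  on~$V$ and $\log |b| \ll_V h^{e+1}$.
\end{Theorem}


\section{Some results on elliptic curves} \label{Ell}

In this section we assume that all endomorphisms of~$E$ are defined over~$k$.
We begin with the form of the Chebotarev theorem that results from
Thm.~\ref{QRH}. The deduction is standard, compare \cite{LO} and~\cite{FSW}.

\begin{Lemma} \label{Cheb}
  There are $c_1, c_2 > 0$, depending only on~$k$, such that the following
  holds. Let $L/k$ be a Galois extension with group~$G$, absolute degree~$n_L$
  and absolute discriminant~$\Delta_L$. Let $\CC \subset G$ be stable under
  conjugation. If $x^\delta \ge c_1 n_L \log |3\Delta_L|$, then at least
  \[ c_2\,\frac{\#\CC}{\#G}\,\frac{x}{\log x} \]
  places~$v$ of~$k$ with $x/2 \le Nv \le x$ are unramified in~$L$ and have
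  their Frobenius class in~$\CC$.
\end{Lemma}

\begin{Proof}
  We can assume that $\CC$ is the class of an element~$\sigma$. Let $\chi$ run
  through the characters of $H = \langle \sigma \rangle$. Then
  $\theta = \sum_\chi \overline{\chi(\sigma)} \operatorname{Ind}_H^G \chi$
  is $\#G/\#\CC$ times the characteristic function of~$\CC$. The functions
  $L(s,\chi)$ are Hecke $L$-functions with product~$\zeta_L(s)$.

  Fix a nonzero smooth function $0 \le \phi \le 1$ supported in $[1/2, 1]$,
  with Mellin transform~$\tilde{\phi}$. For $x \ge 4$, the explicit formula
  gives
  \[ \sum_{v}\sum_{j \ge 1} \theta(\mathrm{Frob}_v^j)\,
        \phi\Bigl(\frac{Nv^j}{x}\Bigr) \log Nv
      = \tilde{\phi}(1)\,x
        - \sum_\chi \overline{\chi(\sigma)}
            \sum_{L(\rho,\chi) = 0} \tilde{\phi}(\rho)\,x^\rho \,,
  \]
  where $\theta$ is averaged over inertia when $v$ is ramified. The function
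  $\zeta_L$ has $O(\log|\Delta_L| + n_L \log(|\tau|+2))$ nontrivial zeros with
  imaginary part in $[\tau, \tau+1]$, and its trivial zeros have order at
  most~$n_L$. By Thm.~\ref{QRH}, the double sum on the right is therefore
  $O(x^{1-\delta}(\log|\Delta_L| + n_L))$. On the left, the terms with
  $j \ge 2$ or $v$ ramified contribute $O_k(n_L (x^{1/2} + \log|\Delta_L|))$.
  For large~$c_1$, the remaining terms add up to at least
  $\tilde{\phi}(1)\,x/2$.
\end{Proof}

\begin{Lemma} \label{Div}
  There is a set~$\CL$ of primes, containing all sufficiently large primes in
  some reduced residue class, such that for every $\ell \in \CL$:
  \begin{enumerate}
    \item $E$ has good reduction above~$\ell$;
    \item $k_\ell$ is linearly disjoint from every Galois extension of~$k$ that
          is unramified above~$\ell$;
    \item the proportion of elements of $\Gal(k_\ell/k)$ that fix a nonzero
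          point of~$E[\ell]$ is at least~$1/\ell$.
  \end{enumerate}
\end{Lemma}

\begin{Proof}
  We consider only primes $\ell \ge 5$ that satisfy~(1) and are unramified
  in~$k$. By the Weil pairing, the determinant maps each inertia group
  above~$\ell$ onto~$\F_\ell^\times$. For~(2), it is enough to show that these
  inertia groups generate $\Gal(k_\ell/k)$.

  If $E$ has no complex multiplication, then $\Gal(k_\ell/k) = \GL_2(\F_\ell)$
  for large~$\ell$, by~\cite{Serre72}. A normal subgroup with surjective
  determinant is not central. So it contains $\SL_2(\F_\ell)$ and is the whole
  group. There are $\ell^3 - 2\ell$ matrices with an eigenvalue~$1$, and this
  gives~(3).

  If $E$ has complex multiplication, we take the large primes that split as
  $\mathfrak{l}\bar{\mathfrak{l}}$ in~$\End(E)$. At each place above~$\ell$,
  one of $E[\mathfrak{l}]$ and $E[\bar{\mathfrak{l}}]$ is unramified, and both
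  cases occur. Hence the inertia groups generate
  $\F_\ell^\times \times \F_\ell^\times$, and (2) and~(3) follow.
\end{Proof}

For the rest of this section, we fix $n \ge 1$, a torsion-free subgroup
$\Gamma \subset E(k)$ and a finite set $F \subset \Selh(k,E^n)$ containing~$0$.
Implied constants may depend on $k$, $E$ and these data. For
$0 \neq z \in \Gh^n$, we define
\[ q(z) = \min\{q \ge 1 : z \notin q\,\Gh^n\} \,. \]
Then $z$ is divisible by the least common multiple of the integers less
than~$q(z)$, and $q(z) \to \infty$ as $z \to 0$.

The next lemma says that a field of small degree suffices to tell $z$ apart
from the elements of~$F$.

\begin{Lemma} \label{Kummer}
  There is an integer $N_1 \ge 1$ with the following property. Let
  $0 \neq z \in \Gh^n$ with $q = q(z) > N_1$. Then there are a Galois extension
  $L_0/k$ of degree $\ll q^6$ and an element $\sigma \in \Gal(L_0/k)$ such
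  that, for every place $v \nmid N_1 q$ of good reduction,
  \begin{enumerate}
    \item $v$ is unramified in~$L_0$;
    \item if $\mathrm{Frob}_v$ is conjugate to~$\sigma$, then
          $\bar{z}_v \neq \bar{u}_v$ for all $u \in F$.
  \end{enumerate}
\end{Lemma}

\begin{Proof}
  For $N' \mid N$, the kernel of $H^1(k_N/k, E[N']) \to H^1(k_N/k, E[N])$ is
  killed by $\#E(k)_\tors$. So by~(S2) there is an integer $m_0 \ge 1$ that
  kills all the groups $H^1(k_N/k, E[N'])$. Let $m_1 \ge 1$ kill the torsion
  subgroup of $E(k)/\Gamma$; it then also kills $E(k)_\tors$. Let $F'$ be the
  set of elements of infinite order in~$F$. By~(S3), we can choose $N_0$ such
  that every $u \in F'$ has order greater than $2 m_0 \#F$ in
  $\Sel^{(N_0)}(k,E^n)$. Put $N_1 = m_0 m_1^2 N_0$ and $N = N_1 q$.

  The class of $u \in F'$ restricts to a homomorphism
  $\alpha_u : \CG_{k_N} \to E^n[N_0]$. As $m_0$ kills the kernel of
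  restriction, $\alpha_u$ has order greater than $2\,\#F$. So its kernel has
  index greater than $2\,\#F$.

  Choose a coordinate $z_j \notin q\,\Gh$ and a point $P \in \Gamma$ congruent
  to~$z_j$ modulo~$N \Gh$. Let $\alpha : \CG_{k_N} \to E[N]$ be the restriction
  of the Kummer class of~$m_1 P$. We claim that $\alpha \neq 0$. Otherwise
  $m_0 m_1 P = N Q$ with $Q \in E(k)$. Then $m_1 Q \in \Gamma$ and
  $m_0 m_1^2 P = N (m_1 Q)$. Since $\Gamma$ is torsion-free, we get
  $P = N_0 q (m_1 Q) \in q \Gamma$, a contradiction.

  The kernels of $\alpha$ and the~$\alpha_u$ have total measure less than~$1$,
  so some $\sigma \in \CG_{k_N}$ lies in none of them. Let $L_0$ be the fixed
  field of their intersection. Our homomorphisms are restrictions of Selmer
  classes over~$k$, so $L_0/k$ is Galois and satisfies~(1). Its degree is at
  most $N^4 \cdot N^2 \cdot N_0^{2n\#F} \ll q^6$.

  Now let $v$ be as in~(2). It splits completely in~$k_N$, and the classes
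  above are nonzero on a decomposition group at~$v$. Since
  $E(k_v)/N E(k_v) = E(\F_v)/N E(\F_v)$, this gives
  \[ m_1 \bar{z}_v \notin N E^n(\F_v) \qquad\text{and}\qquad
     \bar{u}_v \notin N_0 E^n(\F_v) \quad\text{for all $u \in F'$.}
  \]
  The first statement shows that $\bar{z}_v \neq \bar{u}_v$ when $u$ is
  torsion, as $m_1 u = 0$ by~(S1). The second shows it for $u \in F'$, as
  $z \in N_0 \Gh^n$.
\end{Proof}

We can now produce many places at which the group order has the same cofactor.

\begin{Proposition} \label{Cofactor}
  Let $S$ be a finite set of places containing the infinite places and those
  of bad reduction. Let $0 \neq z \in \Gh^n$, and assume that $q = q(z)$ is
  sufficiently large. Let $M$ be the product of the primes less than~$q$.
  Then there are a positive integer $m \le q^{69/\delta}$ and at least
  $q^{2/3}$ places $v \notin S$ such that
  \[ \#E(\F_v) \mid M m \qquad\text{and}\qquad
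     \bar{z}_v \neq \bar{u}_v \quad\text{for all $u \in F$.}
  \]
\end{Proposition}

\begin{Proof}
  Put $x = q^{69/\delta}$, and take $L_0$ and~$\sigma$ from Lemma~\ref{Kummer}.
  Let $d = \ell_1 \cdots \ell_7$ be a product of seven distinct primes
  in~$\CL$ with $q/2 < \ell_i < q$. There are $\gg (q/\log q)^7$ such numbers.
  They divide~$M$ and are prime to~$N_1 q$.

  Let $L = L_0 k_d$. Applying Lemma~\ref{Div},~(2) seven times, we find that
  \[ \Gal(L/k) = \Gal(L_0/k) \times \prod_{i=1}^7 \Gal(k_{\ell_i}/k) \,. \]
  Let $\CC$ be the set of elements whose first component is conjugate
  to~$\sigma$ and that fix a nonzero point in each~$E[\ell_i]$. Its proportion
  is at least $1/(d\,[L_0 : k]) \gg q^{-13}$.

  We have $n_L \ll q^6 d^4 \le q^{34}$. The extension $L/k$ is unramified
  outside $S$ and the divisors of $N_1 q d$, so $\log|\Delta_L| \ll n_L \log q$
  by~\cite[\S\,1.3]{Serre81}. Thus $n_L \log|3\Delta_L| \ll q^{68} \log q$,
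  whereas $x^\delta = q^{69}$. Lemma~\ref{Cheb} therefore gives
  $\gg x/(q^{13} \log q)$ places~$v$ with $x/2 \le Nv \le x$ and Frobenius class
  in~$\CC$. Their norms are so large that they lie outside~$S$ and do not
  divide $N_1 q d$: for $v \mid N_1 q d$ this follows from $v$ being unramified
  in~$L \supset \mu_{N_1 q d}$, unless $v$ lies above one of finitely many
  primes depending only on~$k$. Each of these places satisfies
  $d \mid \#E(\F_v)$ and $\bar{z}_v \neq \bar{u}_v$ for all $u \in F$.

  Letting $d$ vary, we obtain $\gg x/(q^6 (\log q)^8)$ pairs $(d,v)$. For each
  pair, the cofactor $\#E(\F_v)/d$ is a positive integer not exceeding
  $2^8 x/q^7 \le x$. Hence some~$m$ is the cofactor of $\gg q/(\log q)^8$
  pairs. Since $v$ and~$m$ determine~$d$, the places in these pairs are
  distinct.
\end{Proof}


\section{Linear relations modulo primes} \label{Rel}

If a system of linear relations has no solution on a variety in
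characteristic zero, then it has solutions at only finitely many places. We
need a bound for the number of these places in which the exponent depends on
the dimension of the variety, but not on~$n$.

\begin{Proposition} \label{Few}
  Let $V$ be a quasi-projective $k$-variety of dimension at most~$e$, and let
  $\varphi : V \to E^n$ be a morphism. Let $U \ge 2$, and let
  $R \subset \Z^n \cap [-U,U]^n$ be a set of at most~$n$ vectors. Assume that
  the system
  \begin{equation} \label{System}
    a \cdot \varphi(P) = 0 \quad\text{for all $a \in R$}
  \end{equation}
  has no solution $P \in V(\bar{k})$. Then the number of places~$v$ such that
  it has a solution in~$V(\F_v)$ is $\ll U^{3(e+1)}$. The implied constant does
  not depend on $U$ or~$R$.
\end{Proposition}

\begin{Proof}
  Fix a Weierstrass equation for~$E$. We may cover $V$ by finitely many pieces
  and ignore finitely many places. So we can assume that $V$ is affine and
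  integral, and that each component of~$\varphi$ maps into a standard affine
  chart of the projective plane. Let $\mathcal{O} = \Z[\tau_1, \dots, \tau_l]$
  be the coordinate ring of a model of~$V$, a subring of~$k[V]$. We include
  among the~$\tau_i$ the coefficients of the equation and the coordinates of
  the components of~$\varphi$. The $\tau_i$ realize~$V$ as a closed
  $\Q$-subvariety of affine $l$-space.

  We first express~\eqref{System} by polynomials of size $\ll U^3$.
  By~\cite{BosmaLenstra}, there are two addition laws of bidegree $(2,2)$,
  whose coefficients are integer polynomials in those of~$E$, with the
  following property in every characteristic. Applied to two points, each law
  gives either $(0,0,0)$ or coordinates of the sum, and at least one law gives
  the latter. If we substitute triples of polynomials of sizes at most $h_1$
  and~$h_2$, the result has size at most $2h_1 + 2h_2 + O(1)$.

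  Compute $a_i \varphi_i(P)$ from the binary expansion of~$|a_i|$. Each digit
  requires one doubling and at most one addition of~$\pm\varphi_i(P)$. This
  replaces a bound~$h$ for the size by $8h + O(1)$, so the final size is
  $\ll U^3$. Adding the $n$ results changes this by a bounded factor. There are
  $U^{O(1)}$ ways of choosing an addition law at each step. Let
  $p_1, \dots, p_w$ be the third coordinates of all the resulting triples, for
  all $a \in R$. The origin is the only point of~$E$ whose third coordinate
  vanishes. So a point of $\operatorname{Spec} \mathcal{O}$ with values in a
  field satisfies~\eqref{System} if and only if it is a zero of all the~$p_j$.

  Next we replace the~$p_j$ by at most $\dim V + 1$ integral linear combinations
  $f_1, f_2, \dots$ without common zero on~$V$. Suppose that $f_1, \dots, f_i$
  cut out a nonempty set of dimension at most $\dim V - i$. By B\'ezout's
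  inequality, the number~$\nu$ of its geometric components is~$U^{O(1)}$.
  Choose a point on each component. Vanishing at one of these points is a
  nontrivial linear condition on a combination of the~$p_j$, and $\nu$
  hyperplanes cannot cover $\{0, 1, \dots, \nu\}^w$. So there is a
  combination~$f_{i+1}$ with coefficients in this range that vanishes at none
  of the points. It lowers the dimension, and its size is still $\ll U^3$.

  Thm.~\ref{Null} now gives a nonzero integer~$b$ in the ideal of~$\mathcal{O}$
  generated by the~$p_j$, with $\log|b| \ll U^{3(e+1)}$. Every place at which
  \eqref{System} has a solution divides~$b$, and there are at most
  $[k : \Q] \log_2 |b|$ such places.
\end{Proof}


\section{Adelic points on subvarieties of powers of an elliptic curve}
\label{Iso}

The following theorem is the source of all our finiteness results. Recall
the constants $c_0$ and~$c$ from~\eqref{Const}.

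\begin{Theorem} \label{Isolated}
  Assume that all endomorphisms of~$E$ are defined over~$k$. Let
  $\Gamma \subset E(k)$ have rank at most~$r$, where $r \ge 1$. Let $V$ be a
  quasi-projective $k$-variety of dimension at most~$e$, and let
  $\varphi : V \to E^n$ be a morphism whose image meets no algebraic subgroup
  of dimension at most
  \[ s = c_0\,r\,(e+1) \,. \]
  Let $F \subset \Selh(k,E^n)$ be finite, and let $S$ be a finite set of places
  outside of which the models of $E$, $V$ and~$\varphi$ are defined.
  Then for every $z \neq 0$ in a sufficiently small neighborhood of~$0$
  in~$\Gh^n$, there is a place $v \notin S$ such that
  \[ \bar{z}_v \notin \varphi(V(\F_v)) \cup \{\bar{u}_v : u \in F\} \,. \]
\end{Theorem}

\begin{Proof}
  We may add~$0$ to~$F$ and replace $\Gamma$ by a torsion-free subgroup of
  finite index. Let $q = q(z)$ be large, and take $M$, $m$ and a set~$T$ of at
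  least $q^{2/3}$ places from Prop.~\ref{Cofactor}. It suffices to find
  $v \in T$ with $\bar{z}_v \notin \varphi(V(\F_v))$. If $n \le s$, then $V$ is
  empty and we are done. So let $n > s$.

  Write $z = M w$ with $w \in \Gh^n$, and consider the lattice
  \[ \Lambda = \{a \in \Z^n : a \cdot w \in m \Gh\} \,, \]
  of index at most~$m^r$ in~$\Z^n$. For $a \in \Lambda$ we have
  $a \cdot z \in M m\,\Gh$. Hence
  \begin{equation} \label{Killed}
    a \cdot \bar{z}_v = 0
      \quad\text{for all $a \in \Lambda$ and all $v \in T$.}
  \end{equation}
  Let $1 \le \lambda_1 \le \dots \le \lambda_n$ be the successive minima
  of~$\Lambda$ for the maximum norm. By Minkowski's second theorem,
  \[ \lambda_{n-s}^{\,s+1} \le \lambda_1 \cdots \lambda_n \le m^r \,. \]
  So $\Lambda$ contains a set~$R$ of $n-s$ linearly independent vectors of norm
  at most $U = \max\{2, m^{r/s}\}$. Their common kernel in~$E^n$ has
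  dimension~$s$ and therefore misses the image of~$\varphi$.

  By~\eqref{Killed} and Prop.~\ref{Few}, the number of $v \in T$ with
  $\bar{z}_v \in \varphi(V(\F_v))$ is
  \[ \ll U^{3(e+1)} \ll m^{3/c_0} \le q^{207/(\delta c_0)} \le q^{1/2} \,. \]
  The implied constants do not depend on~$z$. For large~$q$, this is less
  than~$\#T$.
\end{Proof}

\begin{Theorem} \label{AML}
  Let $E/k$ be any elliptic curve, and let $\Gamma \subset E(k)$ have rank
  $r \ge 1$. Let $X \subset E^n$ be a closed subvariety of dimension $d \ge 1$.
  Assume that $X - X$ has finite intersection with every algebraic subgroup of
  dimension at most~$c\,r\,d$. Then for every finite set~$S$ of places
  containing the infinite places and those of bad reduction, the set
  \[ \Sigma = \{P \in \Gh^n : \text{$\bar{P}_v \in X(\F_v)$ for all
                                     $v \notin S$}\}
  \]
  is finite. In particular, $\Ad{X}{k} \cap \Gh^n$ is finite.
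\end{Theorem}

\begin{Proof}
  We are free to enlarge $k$ and~$S$, keeping $\Gamma$ fixed. In particular, we
  can assume that the endomorphisms of~$E$ are defined over~$k$. Put $D = X - X$,
  $e = 2d$ and $s = c_0 r (2d+1)$. Let $F$ be the Zariski closure of the set of
  points of~$D$ that lie in an algebraic subgroup of dimension at most~$s$.
  By Cor.~\ref{ZP}, each component of~$F$ lies in an algebraic subgroup of
  dimension at most $s + 2d \le c\,r\,d$. So $F$ is finite, and we can assume
  that $F \subset E^n(k)$.

  Let $V = D \setminus F$. If $S$ is large enough, then the difference of any
  two elements of~$\Sigma$ reduces, at every $v \notin S$, to a point
  of~$V(\F_v)$ or to the reduction of a point of~$F$. By Thm.~\ref{Isolated},
  there is an open subgroup of~$\Gh^n$ that contains no nonzero difference of
  this kind. Its index bounds~$\#\Sigma$.
\end{Proof}

\begin{Remark}
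  Take $\Gamma = E(k)$. The adelic Mordell-Lang conjecture predicts that
  $\Ad{X}{k} \cap \Gh^n$ equals $X(k)$ when $X$ contains no coset of positive
  dimension. Thm.~\ref{AML} gives the finiteness that this would imply. It also
  shows that the Mordell-Weil sieve isolates the rational points: there is
  an~$N$ such that every element of~$\Sigma$ congruent to a point of~$X(k)$
  modulo~$N$ is equal to that point.
\end{Remark}


\section{The Brauer set of a curve} \label{Curves}

For curves, we can trade the hypothesis on $X - X$ for a numerical condition.
We first check that no finiteness is lost by passing to an image of the curve.

\begin{Lemma} \label{Fibers}
  Let $C/k$ be a curve of positive genus, let $K/k$ be finite, and let
  $h : C_K \to Y$ be a nonconstant morphism to a projective $K$-variety. Then
  the map $\Ad{C}{k}^\ab \to \Ad{Y}{K}$ has finite fibers.
\end{Lemma}

\begin{Proof}
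  We can enlarge~$K$ so that $C_K$ embeds into its Jacobian~$J$. Let $b$ bound
  the size of the geometric fibers of~$h$. There are only finitely many
  possibilities for the components at the infinite places. So an infinite fiber
  would contain $b+1$ points, any two of which differ at some finite place.
  Their differences are nonzero elements of $\Selh(K,J)$. By~(S3), those of
  infinite order are all nonzero at some finite place~$w$ of~$K$. Those of
  finite order lie in~$J(K)$ and are nonzero at~$w$ as well. We obtain $b+1$
  distinct points in a fiber of $C(K_w) \to Y(K_w)$, which is impossible.
\end{Proof}

We say that a morphism $f : C \to E^n$ is {\em generating} if its image lies in
no translate of a proper abelian subvariety. If $\psi : E^n \to E^{n'}$ is a
surjective homomorphism over~$\bar{k}$ with $n' \ge 1$, we then write $C_\psi$
for the normalization of the image of~$\psi \circ f$. Its genus is at
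least~$n'$.

\begin{Definition}
  Let $0 \le s \le n-2$. A generating morphism $f : C \to E^n$ is
  {\em $s$-stable} if the covering $C \to C_\psi$ is Galois (possibly of
  degree~$1$) for every surjective $\psi : E^n \to E^{n'}$ with $n' \ge n-s$.
\end{Definition}

\begin{Proposition} \label{Stable}
  Let $\Gamma \subset E(k)$ have rank at most~$r$, where $r \ge 1$, and let
  $f : C \to E^n$ be a $(3 c_0 r + 2)$-stable morphism over~$k$. Then
  $\Sigma = f(\Ad{C}{k}^\ab) \cap \Gh^n$ is finite.
\end{Proposition}

\begin{Proof}
  Put $s = 3 c_0 r$, and define $\varphi : C \times C \to E^n$ by
  $\varphi(x,y) = f(y) - f(x)$. Let $Z$ be the Zariski closure of the set of
  geometric points that $\varphi$ maps into an algebraic subgroup of dimension
  at most~$s$.

  Let $W$ be a component of~$Z$. By Cor.~\ref{ZP}, $\varphi(W)$ lies in an
  algebraic subgroup~$B$ of dimension at most $s+2$. The quotient $E^n/B$ is
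  isogenous to a power of~$E$, so $B$ is killed by a surjection
  $\psi : E^n \to E^{n'}$ with $n' \ge n-s-2$. Thus $\psi f(x) = \psi f(y)$
  on~$W$. Since $C \to C_\psi$ is Galois, this equation defines the union of
  the graphs of the covering transformations and a finite set. We conclude that
  $Z$ consists of the graphs of automorphisms $\sigma_1, \dots, \sigma_a$
  of~$C$ and of points $w_1, \dots, w_b$. By~(S4) we may enlarge~$k$, so we can
  assume that all of these, and the endomorphisms of~$E$, are defined over~$k$.

  Let $P \in \Ad{C}{k}^\ab$ with $f(P) \in \Gh^n$. We apply
  Thm.~\ref{Isolated} with $e = 2$, $V = (C \times C) \setminus Z$ and
  \[ F = \{f(\sigma_i P) - f(P) : 1 \le i \le a\}
           \cup \{\varphi(w_j) : 1 \le j \le b\} \,.
  \]
  Note that $F \subset \Selh(k,E^n)$ by (S1) and~(S4). Let $Q$ be another point
  of $\Ad{C}{k}^\ab$ with $f(Q) \in \Gh^n$, and put $z = f(Q) - f(P)$. Outside a
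  finite set of places that is independent of~$Q$, the pair
  $(\bar{P}_v, \bar{Q}_v)$ lies in~$V(\F_v)$, or satisfies
  $\bar{Q}_v = \sigma_i \bar{P}_v$ for some~$i$, or is the reduction of
  some~$w_j$. So $\bar{z}_v$ lies in $\varphi(V(\F_v))$ or is the reduction of
  an element of~$F$. By Thm.~\ref{Isolated}, we have $z = 0$ as soon as $z$ is
  sufficiently close to~$0$.

  Hence every point of~$\Sigma$ is isolated. Since $\Sigma$ is compact, it is
  finite.
\end{Proof}

Recall that $t(C)$ denotes the maximal length of a tower of non-Galois
coverings $C \to C_1 \to \dots \to C_t$ of curves of genus at least~$2$
over~$\bar{k}$.

\begin{Theorem} \label{Main}
  Let $E/k$ be an elliptic curve of rank $r \ge 1$ such that
  $\Sha(k,E)_\diw = 0$. Let $C/k$ be a curve of genus $g \ge 2$ whose
  Jacobian~$J$ has $E^n$ as a quotient over~$k$. If
  \[ n \ge c\,r\,(t(C) + 1) \,, \]
  then $\Ad{C}{k}^\ab = \Ad{C}{k}^{\Br}$ is finite.
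\end{Theorem}

\begin{Proof}
  The map $x \mapsto [(2g-2)x - K_C]$, where $K_C$ is a canonical divisor,
  followed by $J \to E^n$, is a generating $k$-morphism $f : C \to E^n$.
  By (S1) and~(S4), it maps $\Ad{C}{k}^\ab$ into~$\widehat{E(k)}^n$.

  Put $t = t(C)$ and $s = 6 c_0 r + 2$, so that $n \ge (t+1)s + 2$. We construct
  surjections $\psi_i : E^n \to E^{n_i}$ over~$\bar{k}$ with $n_i \ge n - is$,
  starting with the identity~$\psi_0$. Suppose that $i \le t$ and that
  $C_{\psi_i} \to E^{n_i}$ is not $s$-stable. Then we can compose $\psi_i$ with
  a further surjection to get $\psi_{i+1}$ such that $n_{i+1} \ge n_i - s$ and
  $C_{\psi_i} \to C_{\psi_{i+1}}$ is not Galois. The new curve has genus at
  least $n - (t+1)s \ge 2$.

  We claim that for some~$i \le t$, one of the morphisms
  $C \to E^{n}$ (for $i = 0$) or $C_{\psi_i} \to E^{n_i}$ (for $i \ge 1$) can be
  taken $s$-stable. Indeed, run the construction with $C$ itself in place
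  of~$C_{\psi_0}$. If it does not stop, it yields a tower
  $C \to C_{\psi_1} \to \dots \to C_{\psi_{t+1}}$ of $t+1$ non-Galois coverings,
  contrary to the definition of~$t$.

  So over a finite extension $K/k$ there are a surjection
  $\psi : E^n \to E^{n'}$ and a factorization of~$\psi \circ f$ as
  $C \to C' \to E^{n'}$ whose second map is $s$-stable. We can assume that the
  endomorphisms of~$E$ are defined over~$K$. The group
  $\Gamma = \End(E_K) \cdot E(k)$ has rank at most~$2r$, and $\psi$ maps
  $\widehat{E(k)}^n$ into~$\Gh^{n'}$. By~(S4) and Prop.~\ref{Stable}, applied
  to~$C'$ over~$K$, the image of $\Ad{C}{k}^\ab$ under $\psi \circ f$ is finite.
  Lemma~\ref{Fibers} finishes the proof.
\end{Proof}

\begin{Examples} \label{Ex}
  Let $E(k)$ be infinite and $n \ge 3$. We construct generating curves
  $C \subset E^n$ over~$k$ with $t(C) = 0$ and $C(k) \neq \emptyset$ such that
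  every nonzero quotient of~$J$ has positive rank. For $n \ge c\,r$ and
  $\Sha(k,E)_\diw = 0$, Thm.~\ref{Main} applies to them, whereas
  \cite[Thm.~8.6]{Stoll} does not.

  Choose distinct points $P_1, \dots, P_4 \in E^n(k)$ with
  $P_1 + P_2 = P_3 + P_4$, and a smooth surface $X \subset E^n$ through them
  that is a complete intersection of ample divisors. Then $H^1(X) = H^1(E^n)$,
  and $X$ maps generically finitely to every quotient of~$E^n$ of dimension at
  least~$2$. Consider the hypersurface sections~$C$ of~$X$ of a fixed large
  degree that pass through the~$P_i$. They form a very ample system on the
  blow-up of~$X$ in these points, and their genus satisfies $g > 2n+1$.

  The space $H^1(C)$ is the sum of $H^1(E^n)$ and the vanishing cohomology. The
  latter is irreducible under every subgroup of finite index in the monodromy
  group \cite[Thm.~4.4.1]{Deligne}. Suppose that a very general complex
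  member~$C$ is a covering of degree at least~$2$ of a curve~$C'$ of genus
  $g' \ge 2$. There are only finitely many such~$C'$, so $H^1(C')$ is stable
  under a subgroup of finite index. It cannot contain the vanishing cohomology,
  because $g' \le (g+1)/2 < g - n$. So it lies in~$H^1(E^n)$, and $C$ fails to
  map birationally onto its image in some quotient of~$E^n$ of dimension~$g'$.
  This does not happen for a very general member, as there are only countably
  many quotients. Being such a covering is a constructible condition. Hence
  $t(C) = 0$ on a dense open subset of the linear system.

  For the generic member, $J$ is isogenous to $E^n \times A$ with $A$
  geometrically simple. The class of $P_1 + P_2 - P_3 - P_4$ lies in the kernel
  of $J \to E^n$. It has infinite order, since on the total space of a Lefschetz
  pencil, whose fibers are irreducible, the corresponding combination of
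  sections has self-intersection~$-4$. Both properties persist for the
  $k$-rational members outside a thin set, see \cite{Noot}
  and~\cite[Ch.~11]{SerreMW}.
\end{Examples}


\section{Finite abelian descent and rational points} \label{RatPts}

Following~\cite{Stoll}, a curve is {\em excellent with respect to abelian
coverings} if $\Ad{C}{k}^\ab = C(k)$. For curves of genus at least~$2$, this is
the assertion of Stoll's conjecture. We now pass from finiteness to this
property. The point is that an adelic point lying in no finite subscheme
can lie on at most one irreducible curve.

\begin{Theorem} \label{AlmostAll}
  Let $X$ be one of the following.
  \begin{enumerate}
    \item A product of curves, each of which satisfies the assumptions of
          Thm.~\ref{Main} for some elliptic curve.
    \item A subvariety of~$E^n$ that satisfies the assumptions of
          Thm.~\ref{AML} with $\Gamma = E(k)$, where $\Sha(k,E)_\diw = 0$.
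  \end{enumerate}
  Then there is a finite set~$\mathcal{Y}$ of one-dimensional subvarieties
  of~$X$ with the following property. If $h : C' \to X$ is a nonconstant
  $k$-morphism from a curve and $h(C') \notin \mathcal{Y}$, then
  \[ \Ad{C'}{k}^{\Br} = \Ad{C'}{k}^\ab = C'(k) \,. \]
  In particular, if such a curve has no rational point, then there is a
  Brauer-Manin obstruction.
\end{Theorem}

\begin{Proof}
  By Thm.~\ref{Main} in the first case and Thm.~\ref{AML} in the second,
  together with (S1) and~(S4), there is a finite subset~$\Sigma$ of
  $\prod_{v \nmid \infty} X(k_v)$ that contains the image of $\Ad{C'}{k}^\ab$
  for every morphism $h : C' \to X$. Let $\Sigma'$ consist of the points
  of~$\Sigma$ that do not lie in $\prod_v Z(k_v)$ for any finite subscheme
  $Z \subset X$. Let $\mathcal{Y}$ be the set of $k$-irreducible one-dimensional
  subvarieties~$Y$ such that $\prod_v Y(k_v)$ meets~$\Sigma'$. Two distinct
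  subvarieties of this kind meet in a finite scheme, so
  $\#\mathcal{Y} \le \#\Sigma'$.

  Suppose that $h(C') \notin \mathcal{Y}$, and let $Q \in \Ad{C'}{k}^\ab$. Then
  $h(Q) \notin \Sigma'$. So there is a finite subscheme~$Z$ such that $Q_v$ lies
  in the finite scheme $h^{-1}(Z)$ for all finite~$v$. The genus of~$C'$ is
  positive, because $X$ contains no rational curves. By~(S5), $Q \in C'(k)$.
\end{Proof}

\begin{Theorem} \label{Neighborhood}
  Let $C$ be as in Thm.~\ref{Main}, let $P_0 \in C(k)$, and let
  $\iota : C \to J$ be the embedding with $\iota(P_0) = 0$. Let $C_N \to C$ be
  the pull-back of multiplication by~$N$ on~$J$. Then $C_N$ is excellent with
  respect to abelian coverings for all sufficiently divisible~$N$.
\end{Theorem}

\begin{Proof}
  The set $\iota(\Ad{C}{k}^\ab)$ is a finite subset of the profinite group
  $\Selh(k,J)$. For sufficiently divisible~$N$, it meets $N \Selh(k,J)$ only
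  in~$0$. By (S1) and~(S4), the image in~$C$ of a point
  $Q \in \Ad{C_N}{k}^\ab$ is sent by~$\iota$ into this intersection. So $Q$ lies
  in the fiber above~$P_0$ at all finite places, and (S5) applies.
\end{Proof}

\begin{Remark}
  A curve that is excellent with respect to abelian coverings has no other
  adelic points surviving all finite \'etale coverings.
  By~\cite{OpenAISC}, Grothendieck's section conjecture therefore holds for
  the curves of genus at least~$2$ in Thms.\ \ref{AlmostAll}
  and~\ref{Neighborhood}.
\end{Remark}


\section{Discussion} \label{Disc}

Three restrictions separate our results from Stoll's conjecture, and each of
them enters the proof at a single point.

First, $E$ has to be an elliptic curve. In Prop.~\ref{Cofactor} we use that
there are almost as many places of norm at most~$x$ as there are possible
values of~$\#E(\F_v)$. Removing a factor of size~$q^7$ is then enough to force
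coincidences. For an abelian variety of dimension $g \ge 2$, the group orders
have size~$x^g$, and the box principle gives nothing.

Second, $n$ has to be large compared with~$r$. This is what makes the relations
in the proof of Thm.~\ref{Isolated} small. We have not tried to optimize~$c$,
but even with $\delta = 1/2$ the argument is far from reaching the classical
range.

\begin{Question}
  Does Thm.~\ref{Main} hold under the Dem'janenko-Manin condition $n > r$?
\end{Question}

Third, the argument compares two points of the Brauer set. Their difference is
divisible by all small primes, and this is why the same relations hold at many
places. A single isolated point gives us no such difference to work with. To
prove Stoll's conjecture for all the curves in Thm.~\ref{Main}, it remains to
answer the following.

\begin{Question}
  Is every isolated point of $\Ad{C}{k}^{\Br}$ rational?
\end{Question}


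\end{document}
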